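\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\uth}{\mathrm{U}^{\text{\th}}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\zd}{\operatorname{zdim}}
\newcommand{\asub}{\subseteq^{*}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{proven}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
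\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\claim}[2]{\par\medskip\noindent{\bf Claim #1} {\em #2}\par\smallskip\noindent{\em Proof.}}
\newcommand{\cqed}{\hfill$\square$\par\medskip}

\title{Definably simple dependent groups\\ of finite \th-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an infinite non-abelian definably simple group of finite $\uth$-rank in a rosy theory with NIP either has finite Morley rank or is a simple Lie group over a definable real closed field. Thus the classification of these groups reduces to the Cherlin--Zilber conjecture. It is unconditional in rank at most 3. The main tool is a solution of a version of Hilbert's fifth problem for dependent groups with a definable dimension.
\end{abstract}

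\section{Introduction}

\subsection*{Motivation}

Ealy, Krupi\'nski and Pillay \cite{EKP} proposed superrosy dependent groups as a single setting for algebraic groups and compact Lie groups. Assuming finitely satisfiable generics (fsg), hereditarily in rank 2, they analysed the groups of $\uth$-rank 1 and 2. Krupi\'nski \cite{K1,K2} went on to interpret fields under further hypotheses. Behind this work lies the question of what the simple groups of finite $\uth$-rank are. On the stable side, the expected answer is an old open problem.

\begin{conjecture}[Cherlin--Zilber]\label{CZ}
An infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field.
\end{conjecture}

On the o-minimal side the answer is known \cite{PPS1}. For a Lie algebra $\g$ over a real closed field, write $\Aut(\g)^0$ for the semialgebraically connected component of its automorphism group.

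\begin{theorem}[Peterzil--Pillay--Starchenko]\label{PPS}
An infinite non-abelian definably simple group in an o-minimal structure is definably isomorphic to $\Aut(\g)^0$, for a simple Lie algebra $\g$ over a definable real closed field.
\end{theorem}

We prove that there is nothing in between. No order, topology or measure is assumed.

\begin{main}\label{T1}
Let $G$ be an infinite non-abelian definably simple group of finite $\uth$-rank, definable in a rosy theory with NIP. Then either $G$ has finite Morley rank, or $G$ is definably isomorphic to $\Aut(\g)^0$, for a finite-dimensional simple Lie algebra $\g$ over a definable real closed field.
\end{main}

In the second case the pure group $G$ is elementarily equivalent to a connected simple real Lie group. So Conjecture \ref{CZ}, on which we make no progress, is equivalent to the statement that every group as in Theorem \ref{T1} is an algebraic group over an algebraically closed field or a Lie group over a real closed field. For the groups of \cite{EKP}, the Lie groups that occur are the compact ones.

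\begin{main}\label{T2}
Let $G$ be as in Theorem \ref{T1}, and suppose that it has fsg, or merely that it is definably amenable. Then either $G$ has finite Morley rank, or it is a definably compact simple Lie group over a definable real closed field.
\end{main}

In low rank we obtain a common generalization of the classifications of Fr\'econ \cite{Fr}, whose theorem we use, and of Nesin, Pillay and Razenj \cite{NPR}.

\begin{main}\label{T3}
Let $G$ be as in Theorem \ref{T1}, with $\uth(G)\leq 3$. Then $G$ is isomorphic to $\mathrm{PSL}_2(K)$ with $K$ algebraically closed or real closed, or to $\mathrm{SO}_3(K)$ with $K$ real closed.
\end{main}

The core of the proof does not need simplicity. A \emph{Lie envelope} of $G$ is a topological group which receives a dense homomorphism from $G$, and which near the identity is definable in an o-minimal structure (Definition \ref{envelope}).

\begin{main}\label{T4}
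Let $G$ be an infinite group definable in a theory with NIP and a definable dimension. Then every definable topology on $G$, in the sense of Section \ref{top}, is refined by the topology induced from a Lie envelope.
\end{main}

The o-minimal structure here consists of definable cuts in definable linear orders, and it need not be interpretable. It gives a dense embedding of $G$ into a Lie group over a possibly much larger field. To get back to a definable field, we use Theorem \ref{T4} again to produce involutions, descend through their centralizers to type $A_1$, and recover a field from traces.

Besides Theorem \ref{PPS}, the closest results are those on groups in weakly o-minimal non-valuational structures \cite{El}, in valued fields \cite{GHM}, and on pseudofinite groups of small dimension \cite{Wa,KW}. There an order, a valuation or counting is available from the start. Several of our tools are borrowed. The canonical topology is modelled on Johnson's topology on dp-minimal and dp-finite fields \cite{J1,J2}, and Corollary \ref{field} adapts his comparison of two topologies through a power map. Simon \cite{Si} found $\bigvee$-definable linear quasi-orders in unstable dependent theories and suggested using orders as coordinates; we need definable orders, and construct them differently. The completion by cuts extends a construction of Wencel \cite{We}. Lemma \ref{LP} is the inequality of Larsen and Pink \cite{LP}, as abstracted in \cite{HW,BGT}, and the sumset estimates in Section \ref{simple} are those of Ruzsa \cite{TV}.

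\subsection*{Preliminaries}

We work in a monster model. ``Definable'' means definable with parameters, possibly in an imaginary sort. Parameter sets $A,B$ are small.

\subsubsection*{Dimension}

A \emph{dimension} assigns a natural number to each non-empty definable set so that:
\begin{itemize}
\item $\dim X=0$ if and only if $X$ is finite;
\item $\dim(X\cup Y)=\max(\dim X,\dim Y)$;
\item if all fibres of a definable surjection $X\to Y$ have dimension at least (at most) $k$, then $\dim X$ is at least (at most) $\dim Y+k$.
\end{itemize}
By the Lascar inequalities \cite{On}, $\uth$ is a dimension on the sets where it is finite. A dimension is \emph{definable} if the set $\{b:\dim X_b=k\}$ is $A$-definable for each $A$-definable family $(X_b)$.

Suppose the dimension is definable. Let $\dim(a/A)$ be the least dimension of an $A$-definable set containing $a$. Then $\dim(ab/A)=\dim(a/Ab)+\dim(b/A)$, and we have the usual notions of \emph{independence} and of a \emph{generic} point of a definable set. Genericity always refers to dimension in this paper. A definable subset of $X$ is \emph{heavy} if its dimension is $\dim X$, and \emph{light} otherwise. ``Almost all'' means outside a light set, and $Y\asub Z$ means that $Y\setminus Z$ is light. These notions are first order.

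There is always a current base set, over which generic points are understood to be generic. New parameters are called \emph{independent} if they are independent over the base from the tuple under discussion. We add such parameters to the base freely. By applying an automorphism fixing that tuple, we may take them independent from any further small set.

\begin{lemma}\label{basic}
Assume that the dimension is definable.
\begin{enumerate}
\item A definable equivalence relation has only finitely many heavy classes.
\item Let $D$ be an $A$-definable directed set. For any $B$, the elements of $D$ independent from $B$ over $A$ are cofinal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is immediate from the third axiom. For (2), by compactness we may assume that $B$ is a finite tuple $b$. Given $t_0\in D$, take $\dim D+1$ independent conjugates $(b_i,t_i)$ of $(b,t_0)$, and $t$ above all the $t_i$. By additivity some $b_i$ is independent from $t$. Now move $(b_i,t_i)$ back to $(b,t_0)$.
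\end{proof}

\subsubsection*{Dependence}

Apart from finiteness of VC-dimension and of alternation along indiscernible sequences, we use two standard facts. A dependent group has only boundedly many definable subgroups of finite index, by \cite{BS}. In a rosy dependent group, chains of centralizers have bounded length \cite{EKP}.

\section{Definability of the rank}\label{rank}

In this section $G$ is as in Theorem \ref{T1}, $\dim$ is $\uth$, and $d=\dim G$. The group $G$ has trivial centre and no proper definable subgroup of finite index. A set is \emph{$X$-internal} if it is a definable image of a definable subset of some $X^n$.

\begin{proposition}\label{defdim}
Let $X\subseteq G$ be an infinite definable set of least dimension $s$. Then some $X$-internal subset of $G$ has dimension $d$. Moreover, $\dim$ is definable on quotients of definable subsets of the $G^n$.
\end{proposition}
\begin{proof}
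\claim{1}{The finite members of a definable family of subsets of $G$ have bounded size.}
Otherwise there is an infinite member $F$ such that every formula satisfied by its parameter is satisfied by the parameter of a finite member. Among finite products of two-sided translates of $F$ and $F^{-1}$, choose $P$ of greatest dimension. For $g\in G$, the map $(u,v)\mapsto ugv^{-1}$ cannot be injective on $P\times P$. So every $g$ conjugates some non-trivial element of $P^{-1}P$ into $P^{-1}P$. The same then holds for some finite $P$, and $G$ is covered by finitely many cosets of proper centralizers. By Neumann's lemma one of these has finite index, a contradiction. \cqed

A definable subset of $X$ is finite or of dimension $s$. By Claim 1 and induction on $n$, the dimension is definable on $X^n$. Partitioning by the dimension of fibres, we see that it is definable on every $X$-internal set.

The $X$-internal subsets of $G$ are closed under products, inverses and translations. Let $e$ be their greatest dimension, and call those of dimension $e$ \emph{large}.

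\claim{2}{If $S$ is large, then $C_G(S^{-1}S)=1$.}
If $S,S'$ are large, then some fibre of $S\times S'\to SS'^{-1}$ has dimension $e$. So $S''=S\cap hS'$ is large for some $h$, and
\[ S''^{-1}S''\subseteq S^{-1}S\cap S'^{-1}S'. \]
The groups $C_G(S^{-1}S)$ therefore form a directed family, closed under conjugation. By the chain condition it has a greatest member, which is a proper definable normal subgroup. \cqed

Fix a large $S$, put $D=S^{-1}S$, and take $g\in G$ of $\uth$-rank $d$ over the parameters. By the displayed inclusion, $D_g=\{x\in D:x^g\in D\}$ is large. Choose $x_1,x_2,\dots$ in $D_g$, each of rank $e$ over $g$ and its predecessors. By Claim 2, the centralizer of a non-trivial subgroup meets $D_g$ in dimension less than $e$. Hence $C_G(x_1,\dots,x_m)$ decreases strictly until, for some $m$, it is trivial. The tuple $\bar x\in D^m$ has the greatest possible rank over $g$, so it is \th-independent from $g$. Thus $W=\{h:\bar x^h\in D^m\}$ has dimension $d$. It injects into $D^m$, so it is $X$-internal.

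Finally, for definable $Z\subseteq G^n$, consider the fibres of the map $(z,w)\mapsto zw^{-1}$ from $Z\times W^n$ to $G^n$. They show that $\dim Z=\max_h\dim(h^{-1}Z\cap W^n)$. So the dimension is definable on $G^n$, and hence on quotients.
\end{proof}

\begin{proposition}\label{stable}
If every definable subset of $G$ is light or has light complement, then $G$ has finite Morley rank, equal to $d$.
\end{proposition}
\begin{proof}
Keep $X$ and $W$ as above. A generic $g\in W$ is definable over the base $A$ and some $x_1,\dots,x_n\in X$. Let $j$ be least such that $g$ depends on $x_1\dots x_j$, and put $B=Ax_{<j}$. Since types in $X$ have dimension $0$ or $s$, we get $x_j\in\acl(Bg)\setminus\acl(B)$. So there is a definable $\Gamma\subseteq G\times X$, with infinite projection $X'\subseteq X$, whose fibres over $G$ have size at most some $m$ and whose fibres over $X'$ have dimension at least $d-s$.

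An infinite definable subset of $X'$ meets the fibre over a heavy set of points of $G$, hence over almost all of them. So $X'$ does not contain $m+1$ disjoint infinite definable sets, and it has a strongly minimal subset. Thus we may assume that $X$ is strongly minimal, and then $s=1$. Now $W$ has light complement, so $G=WW^{-1}$ is $X$-internal. On $X$-internal sets Morley rank agrees with $\dim$.
\end{proof}

In the remaining case, name a small set over which $G$ and a heavy subset with heavy complement are defined, and pass to the structure induced on $G$. It has NIP, and a definable dimension on all its imaginary sorts.

\medskip\noindent
\emph{From now on we work in a theory with NIP and a definable dimension. Unless more is said, $G$ is any infinite definable group.}

\section{The canonical topology}\label{top}

\begin{lemma}\label{rect}
Let $(x,y)$ be generic in $X\times Y$ over $A$, and let $S\ni(x,y)$ be $A$-definable. Then there are $X'\ni x$ and $Y'\ni y$, defined over independent parameters, with $X'\times Y'\asub S$.
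\end{lemma}
\begin{proof}
Choose $I=(y_i)_{i<\omega}$ such that $I$ followed by $y$ is indiscernible and independent over $Ax$. The global limit type $q$ of $I$ is $I$-invariant, contains no light subset of $Y$, and is realized over $AIx$ by $y$.

Take a longest Morley sequence $y'_1,\dots,y'_n$ of $q$ over $AI$ such that $x$ is generic over $B=AI\bar y'$ and the truth values of $S(x,y'_j)$ alternate. We may assume that $y\models q|Bx$. By maximality $S(x,y'_n)$ holds. By maximality again, $S(x',y')$ holds whenever $x'\equiv_Bx$, $y'\equiv_By$ and $(x',y')$ is generic over $B$. Apply compactness.
\end{proof}

For heavy $Z\subseteq G$, let $\Delta(Z)=\{g:gZ\cap Z\text{ is heavy}\}$.

\begin{proposition}\label{canon}
The sets $\Delta(Z)$ are heavy, and they form a neighbourhood basis at $1$ for a group topology on $G$. If $S\subseteq G^k$ is definable and $\bar z\in S$ is generic in $G^k$, then $\prod_iVz_i\asub S$ for some neighbourhood $V$ of $1$.
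\end{proposition}
\begin{proof}
The set $\Delta(Z)$ is symmetric, and it contains $z'z^{-1}$ for generic $(z,z')\in Z^2$. Also $\Delta(Zh)=\Delta(Z)$ and $\Delta(hZ)=h\Delta(Z)h^{-1}$. Two heavy sets have right translates with heavy intersection, so we have a filter basis, invariant under conjugation. Call its members basic.

Let $z$ be generic in a heavy $S\subseteq G$, and let $u$ be generic over $z$. Lemma \ref{rect} gives $X'\ni u$ and $Y'\ni u^{-1}z$ such that generic pairs from $X'\times Y'$ have their product in $S$. The set $Z=X'\cap zY'^{-1}$ is heavy, as it contains $u$. For generic $g\in\Delta(Z)$, take $u'$ generic in $Z\cap g^{-1}Z$. Then $(gu',u'^{-1}z)$ is a generic pair from $X'\times Y'$, so $gz\in S$. Thus $\Delta(Z)z\asub S$. The case $k>1$ follows from Lemma \ref{rect}.

Next, let $Z$ be any heavy set and $g\in\Delta(Z)$. There are $z$ and a basic $V$ with $Vz\asub gZ\cap Z$, and then $\Delta(V)g\subseteq\Delta(Z)$. So a basic set contains a right translate of a basic set around each of its points. Now take a basic $V$ with $Vz\asub Z$ for some $z$. For $g,h\in V$ there is a basic $V'$ with $V'g\cup V'h\subseteq V$. Then $gh^{-1}V\cap V$ contains the heavy set $(gh^{-1}V'hg^{-1}\cap V')g$. Hence $VV^{-1}\subseteq\Delta(V)\subseteq\Delta(Z)$.
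\end{proof}

This is the \emph{canonical topology}. It need not be Hausdorff. A \emph{neighbourhood}, without qualification, is a definable neighbourhood of $1$ in it. We say that $X$ \emph{cuts} $Z$ if $Z\cap X$ and $Z\setminus X$ are both heavy in $G$.

\begin{lemma}\label{porous}
For each definable family of subsets of $G$ there is $m$ with the following property. For every generic tuple $\bar z$ from $G$ there is a neighbourhood $V$ such that each member of the family cuts fewer than $m$ of the sets $Vz_i$.
\end{lemma}
\begin{proof}
Let $m$ exceed the VC-dimension. It suffices to treat $m$-tuples. The family omits some pattern on $\bar z$. By Proposition \ref{canon}, it omits this pattern on almost all tuples in some $\prod Vz_i$. A member cutting all the $Vz_i$ would realize it on a heavy set of such tuples.
\end{proof}

By a \emph{definable topology} we mean a group topology $\tau$, coarser than the canonical one, which has a uniformly definable basis at $1$. We write $V\in\tau$ for members of this basis.

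\begin{lemma}\label{deftop}
For each definable family $\Phi$ of subsets of $G$ there is a definable topology, over the same parameters, in which $\Delta(Z)$ is a neighbourhood of $1$ for all heavy $Z\in\Phi$.
\end{lemma}
\begin{proof}
Close $\Phi$ under left and right translations, and let $\Psi$ be the family of symmetric differences $gX\triangle X$ with $X\in\Phi$. For any heavy $Z$, put
\[ U_Z=\{g:\text{ there is no }X\in\Phi\text{ with }Z\asub gX\triangle X\}. \]
These sets are symmetric and increase with $Z$. Also $U_{Zh}=U_Z$ and $U_{hZ}=hU_Zh^{-1}$, so they form an invariant filter basis. If $Z\in\Phi$, then $U_Z\subseteq\Delta(Z)$.

Take $m$ from Lemma \ref{porous} for $\Phi\cup\Psi$. By compactness, the neighbourhoods it gives for generic $2m$-tuples can be taken from one definable family $\mathcal V$. Given $Z$, let $\bar z$ be generic in $Z^{2m}$, with corresponding $V\in\mathcal V$. Each $Z\cap Vz_i$ is heavy.

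Suppose $Z\asub ghX\triangle X$. Then $Z$ is almost covered by $g(hX)\triangle hX$ and $hX\triangle X$. For some $i$ neither of these cuts $Vz_i$, so one of them almost contains it. This proves $U_VU_V\subseteq U_Z$. Hence we have a group topology, with definable basis $(U_V)_{V\in\mathcal V}$.

Finally, shrink $V$ so that $Vz_i\asub Z$ for all $i$. Each $X\in\Phi$ fails to cut some $Vz_i$. For $g\in\Delta(V)$, the sets $X$ and $gX$ then agree almost everywhere on the heavy set $(gV\cap V)z_i$. So $\Delta(V)\subseteq U_Z$.
\end{proof}

We will use two consequences without comment. First, suppose that for every point of a type-definable set, all sufficiently small neighbourhoods have a given first order property. By compactness, such neighbourhoods can be found in a single definable topology. Second, every $g\in G$ has arbitrarily small $\tau$-open neighbourhoods with independent parameters. Indeed, take a small symmetric open $V$ with independent parameter, by Lemma \ref{basic}(2), and use $Vug$ with $u$ generic in $V$.

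\section{Lines and their completions}

A \emph{line} is a definable dense linear order $R$ without endpoints, together with a definable map onto $R$ under which every non-empty open interval has heavy preimage. Its \emph{completion} $\bar R\supseteq R$ is the ordered set of all definable cuts, including $\pm\infty$. It is a small union of definable sets, and a \emph{definable} subset of $\bar R$ is required to lie in finitely many of them.

We write $\bar R^n$ for a product of $n$ completions, possibly of different lines. Unless stated otherwise, intervals have endpoints in $R\cup\{\pm\infty\}$, and a \emph{box} is a product of non-empty open intervals of $\bar R$, the sets $[-\infty,c)$ and $(c,+\infty]$ counting as open. A box around a given point can always be shrunk to a \emph{generic} one, whose finite endpoints are the images of a generic tuple. Its parameters are then independent.

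For definable $S\subseteq\bar R^n\times\bar R$ and $a\in\bar R^n$, let $S[a]$ be the fibre of the closure $\cl S$ over $a$. Consider the closed intervals $J$ such that $S\cap(O\times J)=\emptyset$ for some box $O\ni a$. The union of two overlapping such intervals is another. By Lemma \ref{basic}(1) they have finitely many maximal convex unions, and the ends of these are definable cuts. We conclude:
\begin{itemize}
\item[$(*)$] $S[a]$ is a finite union of points and closed intervals with endpoints in $\bar R$. If a closed interval $J$ misses $S[a]$, then $S$ misses $O\times J$ for some box $O\ni a$.
\end{itemize}

A \emph{locus} of $a\in\bar R^n$ over $A$ is an $A$-definable set $L\ni a$ with the following property: for every $S\ni a$ defined over independent parameters, there is a box $O\ni a$ with $L\cap O\subseteq\cl S$.

\begin{lemma}\label{locus}
Every point has a locus.
\end{lemma}
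\begin{proof}
We use induction on $n$. Let $L$ be a locus of $a$, and consider $(a,b)$.

\medskip\noindent
{\bf Case 1.} {\em For every $S\ni(a,b)$ over independent parameters, $b$ is interior to $S[a]$.}

Given $S$, take a generic interval $J\ni b$ inside $S[a]$. The set of $a'\in L$ with $J\subseteq S[a']$ contains $a$, so it is dense in some $L\cap O$. Thus $(L\cap O)\times J\subseteq\cl S$. Hence $L\times D$ is a locus, for any $A$-definable $D\supseteq R\cup\{b\}$.

\medskip\noindent
{\bf Case 2.} {\em For some such $S$, the point $b$ is not interior to $S[a]$.}

Let $S'$ consist of the $(a',b')\in S$ with $a'\in L$ and $b'$ not interior to $S[a']$. If $S'[a]$ contained an interval, then as in Case 1 $\cl S'$ would contain some $(L\cap O)\times J$, and the points of $S'$ in this set would contradict the definition. So $S'[a]$ is finite. Isolate $b$ in it by a generic closed interval $J$, and keep only those $(a',b')\in S'$ with $S'[a']\cap J=\{b'\}$. By $(*)$ we obtain the graph of a continuous function $h_c$, with $c$ independent and $h_c(a)=b$. It remains to remove $c$.

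Let $c'$ be a conjugate of $c$ over $Aab$, independent from $c$ over $Aab$. Then $h_c$ and $h_{c'}$ agree at $a$, hence on a dense subset of some $L\cap O$. So over any sub-box $O_e\subseteq O$ their graphs have the same closure. If the parameter $e$ is generic, the code of this closure lies in $\dcl(Aec)\cap\dcl(Aec')\subseteq\acl(Ae)$. By compactness there is a formula $\psi(e,s)$, with at most $m$ solutions for each $e$, which the code satisfies for almost all $e$ with $O_e\subseteq O$.

Call $h_{c''}|O''$ a \emph{sheet} if it is continuous, its domain is a dense subset of $L\cap O''$, and it satisfies $\psi$ in this way over almost all sub-boxes of $O''$. The union $M$ of the graphs of all sheets is $A$-definable and contains $(a,b)$.

Suppose $M[a]$ contains an interval. Then $\cl M$ contains some $(L\cap O)\times J$. Take $m+1$ disjoint closed subintervals of $J$. Shrinking the box successively, we find $m+1$ sheets over one box meeting $L$, with values in these respective subintervals. This contradicts the choice of $\psi$. So $M[a]$ is finite.

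Now let $S\ni(a,b)$ be any set over independent parameters. Choose a generic $J$ isolating $b$ in $M[a]$, and shrink $S$ so that $M[a']\cap J=\{b'\}$ for all $(a',b')\in S$, with $a'\in L$. The projection of $S$ is dense in some $L\cap O$. A point of $M\cap(O\times J)$ lies on a sheet. Over each nearby point of the projection of $S$, the closure of this sheet has a nearby point, by $(*)$, and that point must be the point of $S$. So $M\cap(O\times J)\subseteq\cl S$, and $M$ is a locus.
\end{proof}

Call $a\in\bar R^n$ \emph{free} over $A$ if it lies in no nowhere dense $A$-definable set. For a definable map $F$ on $Z$, say that $F(Z)$ is \emph{essentially dense} in a box if every sub-box has heavy preimage.

\begin{corollary}\label{free}
\begin{enumerate}
\item If $a\in S$, with $S$ defined over $A$, and $a$ lies in no $A$-definable nowhere dense subset of $S$, then $S$ is a locus of $a$. In particular, a free point stays free over independent parameters.
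\item If $a$ is free and $(a,b)$ is not, then $b=h(a)$ for a continuous function $h$ defined over independent parameters.
\item If $z$ is generic in $Z$ and $F(z)$ is free, then $F(Z)$ is essentially dense in a box around $F(z)$. Conversely, if $F(Z)$ is essentially dense in $O$, then over any small set there is such a $z$ with $F(z)\in O$.
\item Given a definable family of maps into lines, there is a bound on the length of a free tuple $(f_1(z),\dots,f_n(z))$ with the $f_i$ from the family.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Take a locus $L\subseteq S$. The points of $L$ near which $L$ is not dense in $S$ form a nowhere dense subset of $S$.
(2) In Case 1 above, $(a,b)$ would be free.
(3) Discard the points of $Z$ whose image has a neighbourhood with light preimage. This keeps $z$, because the neighbourhood may be taken generic. The image of what remains is dense near $F(z)$. The converse is compactness.
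(4) If the image of $(f_1,\dots,f_n)$ is dense around $(c_1,\dots,c_n)$, then all Boolean combinations of the sets $\{f_i<c_i\}$ are non-empty. Apply NIP.
\end{proof}

A \emph{gauge} on a line is a definable family $\mathcal J_t$ of sets of open intervals, decreasing as $t$ increases in a definable directed set, such that each $\mathcal J_t$ covers $\bar R$, and no non-empty open interval lies in a member of $\mathcal J_t$ for every $t$.

\begin{theorem}\label{omin}
The completions of gauged lines, with a predicate for the closure of each definable subset of each $\bar R^n$, form an o-minimal structure $\R$ with quantifier elimination.
\end{theorem}
\begin{proof}
A definable downward directed family of non-empty subsets of $\bar R^n$ has a cluster point, definable uniformly in the family. To find it, take the lower limit of the first coordinate, add its neighbourhoods to the family, and continue. It follows that $\pi(\cl S)=\cl(\pi S)$ for every coordinate projection $\pi$.

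Call $C\subseteq\bar R^n$ \emph{$A$-closed} if it is the complement of the union of an $A$-definable family $\mathcal O$ of boxes. Closures of $A$-definable sets are $A$-closed. For the converse, call a product of members of the $\mathcal J_t$ a $t$-box. A closed box $Q$ meets $C$ if and only if for every $t$ some $t$-box meets $Q$ and lies in no member of $\mathcal O$. Indeed, in the latter case take a cluster point $p$ of the unions of these $t$-boxes. By the gauge condition, every neighbourhood of $p$ contains one of them, so $p\in Q\cap C$. Letting $Q$ vary, we obtain an $A$-definable dense subset of $C$.

Thus the $A$-closed sets are the closures of $A$-definable sets, and they are closed under finite unions, finite intersections, products and projections. Let $\mathcal S_n$ be the Boolean algebra they generate on $\bar R^n$. Let $\pi$ forget the last coordinate, and write $C_J$ for $C\cap(\bar R^n\times J)$.

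\claim{}{Let $C,D\subseteq\bar R^{n+1}$ be $A$-closed, and $P=\pi(C\setminus D)$. Every $a\in\bar R^n$ lies in a member of $\mathcal S_n$ which is contained in $P$ or disjoint from $P$.}
Let $L$ be the closure of a locus of $a$, and assume $C\subseteq L\times\bar R$. Then $P$ has an $A$-definable dense subset $P_0$. If $a\notin\cl P_0$, use $L\setminus\cl P_0$. Otherwise $P_0$ is dense in $L$ near $a$. Let $O^+$ be the union of the boxes $O$ such that $L\cap O\subseteq\pi(C_J)\setminus\pi(D_J)$ for some closed interval $J$. These boxes form an $A$-definable family.

By compactness, the points $a'\in P_0$ lying in no $A$-definable nowhere dense subset of $P_0$ are dense in $P_0$. Each of them lies in $\pi(C_J)\setminus\pi(D_J)$ for a generic $J$. By Corollary \ref{free}(1), those close to $a$ belong to $O^+$. So the $A$-closed set $L\setminus O^+$ is nowhere dense in $L$ near $a$, and it cannot contain $a$. Use $L\cap O^+$. \cqed

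We show by induction on $n$ that every ultrafilter on $\mathcal S_n$ is realized by a point and that $\pi(\mathcal S_{n+1})\subseteq\mathcal S_n$. The first statement for $n$ implies the second, by the Claim and compactness of the Stone space. Given both, take an ultrafilter on $\mathcal S_{n+1}$, and realize its restriction by $a$. The fibres over $a$ of its members are non-empty, and by $(*)$ they are finite unions of points and intervals. By saturation they have a common point. This proves quantifier elimination, and o-minimality follows from $(*)$.
\end{proof}

Each argument below involves finitely many lines, which can be concatenated into one sort. An $\R$-definable set meets each definable set in a definable set. By compactness, an $\R$-definable function restricts to a definable function on any definable set.

\section{Lie envelopes}

\begin{definition}\label{envelope}
A \emph{Lie envelope} of $G$ consists of a Hausdorff topological group $E$, a homomorphism $\iota:G\to E$ which is continuous for the canonical topology and has dense image, and a homeomorphism $\chi$ from a box $O_0$ in gauged lines onto an open neighbourhood of $1$ in $E$, such that:
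\begin{enumerate}
\item the partial map $\chi^{-1}\iota$ is definable;
\item for each group word $w$ with coefficients in $\iota(G)$, the set of $\bar p$ with $w(\chi(p_1),\dots,\chi(p_k))=1$ is $\R$-definable.
\end{enumerate}
\end{definition}

To prove Theorem \ref{T4} we first need lines. They will come from families of sets whose boundaries pass through at most one generic point.

A \emph{definable filter} on $W$ is a filter of definable sets, possibly improper, which contains the complements of light sets, and in which membership is definable in families. When we generate such a filter, these complements are always included. It \emph{decides} $S$ if it contains $S$ or $W\setminus S$. For a definable family $(Y(z))_{z\in W}$ of subsets of $G$, put
\[ W_w=\{z\in W:w\in Y(z)\},\qquad C(Z)=\{z\in W:Y(z)\text{ cuts }Z\}. \]

\begin{lemma}\label{zero}
Let $\F$ be a definable filter on $W$, and let $w\in G$ be generic. If $W\setminus C(Vw)\in\F$ for a neighbourhood $V$, then $W_{w'}=W_w$ modulo $\F$ for almost all $w'\in Vw$. If every generic $w$ has such a $V$, then the sets $W_w$ with $w$ generic fall into finitely many classes modulo $\F$.
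\end{lemma}
\begin{proof}
Let $w'$ be generic in $Vw$, and let $z\notin C(Vw)$ be generic over everything. Both $w$ and $w'$ are generic over $z$. By Proposition \ref{canon}, $Y(z)$ takes at each of them the value it takes almost everywhere on $Vw$. The second assertion follows from Lemma \ref{basic}(1).
\end{proof}

A definable map $F:W\to\bar R^n$ \emph{controls} the family $Y$ on $W$ if for every generic $(z,w)\in W\times G$ there is a box $O\ni F(z)$ such that $F^{-1}(O)$ is almost contained in $W_w$ or in its complement. We allow $n=0$. Control passes to heavy subsets of $W$. If a continuous function of $F$ controls $Y$, then so does $F$.

\begin{lemma}\label{pencil}
Suppose that for each generic $(w,w')\in G^2$ there is a neighbourhood $V$ with $C(Vw)\cap C(Vw')=\emptyset$. Then on some heavy subset of $W$, the family $Y$ is controlled by a single map to a line, or by the empty tuple.
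\end{lemma}
\begin{proof}
Take the neighbourhoods $V$ from one definable topology $\tau$. Call $w$ \emph{active} if the set of $w'$ for which $W_w\triangle W_{w'}$ is light is itself light. If no generic point is active, then the generic $W_w$ are finite in number up to light sets, and the empty tuple controls $Y$ on a heavy atom. So fix an active generic $w_0$.

If $W$ is divided into finitely many pieces over independent parameters, then $w_0$ is active for one of them. Otherwise its classes for the pieces would be heavy, hence algebraic over these parameters, and their intersection would be heavy too. We will repeatedly replace $W$ by such a piece.

Let $\mathcal B_w$ be the definable filter generated by the sets $C(Vw)$, $V\in\tau$. By Lemma \ref{zero} it is proper when $w$ is generic and active. By the hypothesis and the same lemma, the generic $W_w$ fall into finitely many classes modulo $\mathcal B_{w_0}$. Choose generic representatives and pass to an atom of them. Now $\mathcal B_{w_0}$ decides $W_w$ for almost all $w$. Let $P$ be the heavy set of active points with this property.

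\claim{1}{After shrinking $W$ and $P$, for generic $(w,w')\in P^2$ one of $W_w,W_{w'}$ is almost contained in the other.}
Let $S$ be whichever of $W_w$ and its complement is not in $\mathcal B_{w'}$. Define $S'$ symmetrically, and put $D(w,w')=S\cap S'$. There is $V\in\tau$ for which the three sets
\[ C(Vw)\cap S',\qquad C(Vw')\cap S,\qquad C(Vw)\cap C(Vw') \]
are light. Move $(w,w')$ to a generic point of $Vw\times Vw'$, so close that the same sides are chosen. A generic $z$ outside $C(Vw)\cup C(Vw')$ keeps both its truth values. A generic $z\in C(Vw)$ lies outside $S'$ and outside $C(Vw')$, so it is outside $D$ before and after the move. The same applies to $C(Vw')$. Thus $D$ changes only by a light set.

By Lemma \ref{basic}(1) there are finitely many sets $D(w,w')$ up to light sets. Pass to an atom of these, and restrict $P$ to the points which are still active. Each $D(w,w')$ is now light or almost all of $W$. The latter is impossible, since its complement belongs to the proper filter $\mathcal B_w$. So one of the four cells determined by $W_w$ and $W_{w'}$ is light.

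As $w_0$ is active, $W_{w_0}$ and its complement are heavy. Choose generic $z_1\in W_{w_0}$ and $z_0\notin W_{w_0}$, and restrict $P$ to $Y(z_1)\setminus Y(z_0)$. The cells containing $z_1$ and $z_0$ are heavy, so the light cell is a difference. \cqed

Put $z\leq z'$ if $Y(z)\cap P\asub Y(z')$. By Claim 1 any two generic points are comparable, so after removing a light set this is a linear quasi-order. On a heavy class, each $W_w$ with $w$ generic in $P$ is almost everything or almost nothing. So we may remove the finitely many heavy classes, and the generic points of $P$ stay active.

Now identify two points when the set between them is light. The new classes are light: a heavy one would contain three independent generic points, and the middle one shows that the set between the other two is heavy. After removal of endpoints, the quotient map $f:W\to R$ makes $R$ a line. For generic $w\in P$, the set $W_w$ is almost equal to $\{f>c(w)\}$ for a cut $c(w)$. By the definition of the order, every interval contains $c(w)$ for a heavy set of $w$.

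\claim{2}{$f$ controls $Y$.}
Let $w'$ be generic. Suppose there is an interval $J$ such that $W_{w'}$ and its complement are both heavy over every subinterval. Choose $w\in P$ generic over $w'$ and $J$, with $c(w)\in J$. Given $V\in\tau$, a generic $w_1\in Vw\cap P$ has $c(w_1)\neq c(w)$. Almost all $z$ with $f(z)$ between these cuts belong to $C(Vw)$. So $\mathcal B_w$ does not decide $W_{w'}$, a contradiction.

Hence the intervals over which $W_{w'}$ is almost everything or almost nothing have dense union. By Lemma \ref{basic}(1) there are finitely many maximal ones, so this union is cofinite. It therefore contains $f(z)$ whenever $z$ is generic over $w'$.
\end{proof}

The next step produces small sets whose translates are described by maps to lines. We make the boundary of a translate of $X$ pass through as many generic points as possible, and take a limit.

\begin{proposition}\label{small}
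For every neighbourhood $X$ there are heavy sets $Y\subseteq XX$ and $W\subseteq G$, and a definable map from $W$ to a product of lines which controls the family $(gY)_{g\in W}$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{porous} to the left translates of $X$, and let $\tau$ contain the resulting neighbourhoods for generic $m$-tuples. For a neighbourhood $U$ and $\bar z\in G^k$, let $\F(U,\bar z)$ be the definable filter on $G$ generated by $U$ and the sets
\[ \{x:xX\text{ cuts }Vz_i\},\qquad V\in\tau,\ i\leq k. \]
Let $k<m$ be greatest such that for every $U$ this filter is proper for some generic $\bar z\in G^k$. Choose $U_0$ for which it is improper for all generic $(k+1)$-tuples, with $U_0^{-1}U_0\subseteq X$. Choose $U_1$ with $U_1U_1\subseteq U_0$, and a generic $\bar z\in G^k$ with $\F(U_1,\bar z)$ proper.

By Lemma \ref{zero}, the conditions ``$w\in xX$'' on $x$, for $w$ generic over $\bar z$, fall into finitely many classes modulo $\F(U_0,\bar z)$. Choose generic representatives $w_1,\dots,w_r$, and an atom $Q$ of the corresponding conditions which is consistent with $\F(U_1,\bar z)$. Add the $w_j$ to the base. Let $\mathbf W$ be the heavy set of $\bar z$ such that $\F(U_1,\bar z)+Q$ is proper and $\F(U_0,\bar z)+Q$ decides ``$w\in xX$'' for almost all $w$. Define
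\[ Y(\bar z)=\{w:\ \text{``$w\in xX$'' belongs to }\F(U_0,\bar z)+Q\}. \]
For $\bar z\in\mathbf W$ we have $U_0\subseteq Y(\bar z)\subseteq XX$.

\claim{1}{Let $\bar z\in\mathbf W$ be generic. For almost all $g$ in some neighbourhood, $g\bar z\in\mathbf W$ and $Y(g\bar z)$ is almost equal to $gY(\bar z)$.}
Some open product set around $\bar z$, with independent parameters, is almost contained in $\mathbf W$. For small generic $g$, the tuple $g\bar z$ is a generic point of it, so $g\bar z\in\mathbf W$. By Lemma \ref{zero}, ``$g^{-1}w_j\in xX$'' is then equivalent to ``$w_j\in xX$'' modulo $\F(U_0,\bar z)$. So if also $g\in U_1$, left multiplication by $g$ carries $\F(U_1,\bar z)+Q$ to a proper filter containing $\F(U_0,g\bar z)+Q$. \cqed

\claim{2}{After enlarging the base, there are a generic $\bar z\in\mathbf W$, sets $Z_i\ni z_i$ and maps $F_i$ from $Z_i$ to products of lines, such that each $F_i(z_i)$ is free and $F_i$ controls $Y$ as a family in its $i$th variable whenever the other variables are generic in $\prod_{j\neq i}Z_j$.}
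We treat one coordinate at a time, say the first. Fix generic values $z_2,\dots,z_k$. For generic $(w,w')$, the filter $\F(U_0,z_2\dots z_kww')$ is improper. So for some $V$, almost no $xX$ with $x\in U_0$ cuts all of $Vz_2,\dots,Vz_k,Vw,Vw'$. Then no $Y(\bar z)$ with $\bar z\in\mathbf W$ cuts both $Vw$ and $Vw'$: four generic points would witness this, and a heavy set of $x\in U_0$ would have the same values there while cutting each $Vz_j$.

By Lemma \ref{pencil}, a map $f_b$ (possibly empty) controls $Y$ in the first variable on a heavy set. Here $b$ includes $z_2,\dots,z_k$ and the parameters of that set. Choose a new $z_1$, generic in that set over $b$. Among tuples $F_1$ of maps $f_{b'}$ from the same definable family, with parameters independent from $z_1$ and $F_1(z_1)$ free, take one of greatest length, by Corollary \ref{free}(4). We may assume that its parameters are independent from $z_1b$. By maximality and Corollary \ref{free}(2), $f_b$ is a continuous function of $F_1$ on a set containing $z_1$, defined over parameters independent from $z_1$.

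This set almost contains an open set $Z_1\ni z_1$ whose parameters are independent from everything. Add the parameters of $F_1$ and $Z_1$, but not $b$, to the base. The statement that $F_1$ controls $Y(\,\cdot\,,z_2,\dots,z_k)$ on $Z_1$ is a formula true of the generic tuple $\bar z$, and we shrink $\mathbf W$ accordingly. When all coordinates are done, shrink the $Z_i$ so that $\prod Z_i\asub\mathbf W$. \cqed

\claim{3}{$F=(F_1,\dots,F_k)$ controls $Y$ on a heavy subset of $\mathbf W$.}
Let $w$ be generic over $\bar z$, and let $S$ be the set of tuples $\bar z'$ for which $Y(\bar z')$ and $Y(\bar z)$ agree at $w$. Suppose we have generic boxes $O_j\ni F_j(z_j)$, for $j<i$, such that $(z'_1,\dots,z'_{i-1},z_i,\dots,z_k)\in S$ for almost all $\bar z'\in\prod_{j<i}F_j^{-1}(O_j)$. Let $Z_i'$ be the set of points which can replace $z_i$ in this statement. By Corollary \ref{free}(3), $F_i(Z_i')$ is essentially dense in a generic box $O_i\ni F_i(z_i)$.

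Take generic $\bar z'$ as above, and generic $z_i'\in F_i^{-1}(O_i)$. By Claim 2, membership in $S$ is almost constant, as a function of the $i$th variable, over a box around $F_i(z_i')$. The preimage of that box meets $Z_i'$ in a heavy set. So $(\bar z',z_i',z_{i+1},\dots,z_k)\in S$, and the induction continues. We obtain the condition in the definition of control at $\bar z$, for almost all $w$. It holds on a heavy set of tuples. \cqed

Replace $\mathbf W$ by this heavy set, fix a generic $\bar z$ in it, and put $Y=Y(\bar z)$. Let $W$ be the set of $g$ satisfying the conclusion of Claim 1. Then $g\mapsto F(g\bar z)$ controls $(gY)_{g\in W}$. Indeed, if $w$, a box $O$ and $g$ are generic over $\bar z$, then $g\bar z$ is generic over $w$ and $O$, so Claim 3 applies to it.
\end{proof}

Let $Z\subseteq G$ be heavy. A definable map $F:Z\to\bar R^n$ \emph{determines $\tau$ at $x$} if for every $V\in\tau$ there is a box $O\ni F(x)$ with $F^{-1}(O)\asub Vx$.

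\begin{proposition}\label{determine}
For every definable topology $\tau$, some $F$ determines $\tau$ at a generic point.
\end{proposition}
\begin{proof}
For each $V\in\tau$, Proposition \ref{small} gives a set $Y$ with $YY^{-1}\subseteq V$ and a controlling tuple of maps. There are only a small number of formulas, and any small subset of $\tau$ has a lower bound. So one definable family $\Phi$ of maps to lines serves for all $V$. Close it under left translation. Choose a tuple $F$ from $\Phi$ and a generic $x$, over a base $A$, with $F(x)$ free and $F$ as long as possible.

Let $Y$ be one of these sets, and let $g$ be generic with $F(g)$ free, over a base including the parameters of $Y$. Translate the set $W$ from Proposition \ref{small} by an independent element so that it contains $g$. By maximality and Corollary \ref{free}(2), we get:
\begin{itemize}
\item[$(\dagger)$] $F$ controls the left translates of $Y$ on a set containing $g$, defined over independent parameters.
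\end{itemize}

Suppose that no restriction of $F$ to a $\tau$-open set $N\ni x$ with independent parameters determines $\tau$ at $x$. Then each such $N$ contains another, $N'$, such that $(N\setminus N')\cap F^{-1}(O)$ is heavy for all $O\ni F(x)$. This is a first order property of the free point $F(x)$, so $F(N\setminus N')$ is essentially dense in a box around $F(x)$.

Let $\lambda=(|T|+|A|)^+$. Construct such pairs $N_\alpha\supseteq N'_\alpha$, and $V_\alpha\in\tau$, for $\alpha<\lambda$, so that $N_\beta V_\alpha\subseteq N_\alpha'$ when $\alpha<\beta$. Put $Z_\alpha=N_\alpha\setminus N'_\alpha$. By saturation all $F(Z_\alpha)$ are essentially dense in one box, and we may choose $Y$ with $YY^{-1}$ inside every $V_\alpha$. The sets $Z_\alpha Y$ are then pairwise disjoint. Let $B$ be $A$ together with the parameters of $Y$.

Suppose that $F$ controls $(gY)$ on $W$ and that $F(W)$ is essentially dense in a box $O_e$. To each $w$ associate the set of sub-boxes $O\subseteq O_e$ such that $w\in gY$ for almost all $g\in W\cap F^{-1}(O)$. Let $s(W,e)$ be the code of this function of $w$ modulo light sets. By control, $s(W,e)$ does not change when $W$ is replaced by a subset whose image is still essentially dense in $O_e$.

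We now shrink the box $\lambda$ times. At stage $\alpha$, choose $g\in Z_\alpha$ generic over all earlier parameters, with $F(g)$ free and in the current box. Take $W_c\ni g$ as in $(\dagger)$. Let $c'$ be a conjugate of $c$ over $Bg$, independent over $Bg$ from everything else, and put $W_\alpha=W_c\cap W_{c'}\cap Z_\alpha$. Shrink the box so that $F(W_\alpha)$ is essentially dense in it. At limit stages use saturation.

Finally, take a generic box $O_e$ inside all these boxes. For each $\alpha$,
\[ s(W_\alpha,e)=s(W_c,e)=s(W_{c'},e)\in\dcl(Bec)\cap\dcl(Bec')\subseteq\acl(Be). \]
By control, $s(W_\alpha,e)$ has non-empty values on a heavy set of $w$, and this set lies in $Z_\alpha Y$. So these $\lambda$ elements of $\acl(Be)$ are distinct, a contradiction.
\end{proof}

\setcounter{proven}{3}
\begin{proven}
Every definable topology $\tau$ on $G$ is refined by the topology induced from a Lie envelope.
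\end{proven}
\begin{proof}
Choose $F:Z\to\bar R^n$ determining $\tau$ at a generic point $x$, with $n$ least. Then $F(x)$ is free, since otherwise Corollary \ref{free}(2) would let us drop a coordinate. Shrinking $Z$, we may assume that $F$ determines $\tau$ at every point of $Z$. The set $F(Z)$ is essentially dense in a box $L=\prod L_i$, which we shrink as needed. Call a box $O\subseteq L$ \emph{$V$-small} if $F^{-1}(O)\asub Vg\cap gV$ for some $g$. For each $V\in\tau$ the $V$-small boxes have dense union.

\claim{1}{After shrinking, each $L_i$ is gauged.}
Take $i=1$, and fix a free $a\in\prod_{j>1}L_j$. Let $\mathcal J_V$ consist of the intervals $J$ such that $J\times O$ is $V$-small for some $O\ni a$. Let $J_0$ be a generic interval, and let $V$ be independent from $a$. The boxes $O$ such that $J\times O$ is $V$-small for some $J\subseteq J_0$ have dense union, and so this union contains $a$. Hence $\bigcup\mathcal J_V$ is dense for all $V$, by Lemma \ref{basic}(2).

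A nowhere dense definable subset of $\bar R$ is finite, by $(*)$. If a cut is not covered by some $\mathcal J_V$, we may take $V$ independent from it, so the cut is algebraic over $a$ and the base. There are few such cuts, and by saturation we can shrink $L_1$ so that its closure avoids them.

Suppose that some interval $J$, which we may take generic, lies in all $\mathcal J_V$. Let $O_V$ be the union of the $O$ with $J\times O$ $V$-small. The free point $a$ lies in all $O_V$, so these sets are all dense in one box $O'$. Choose a generic $x'\in F^{-1}(J\times O')$ with $F(x')$ free. Its last $n-1$ coordinates lie in $O_V$ for every independent $V$. So they determine $\tau$ at $x'$ on $F_1^{-1}(J)$, contrary to the minimality of $n$. \cqed

For each $V$, the points of $L$ in no $V$-small box form a nowhere dense closed set. By the proof of Theorem \ref{omin}, the union of these sets has a definable dense subset. By Lemma \ref{basic}(2) this subset has no free point, so it is nowhere dense. We may therefore assume that $L$ is a closed box and that each of its points lies in a $V$-small box for every $V$.

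Let $\iota:G\to\hat G$ be the Hausdorff completion of $(G,\tau)$ for the two-sided uniformity. For $p\in L$, the definable filter generated by the sets $F^{-1}(O)$, $O\ni p$, is proper and Cauchy. Let $\theta(p)\in\hat G$ be its limit. The map $\theta$ is continuous, and $\theta F=\iota$ on $F^{-1}(L)$.

For a word $w$ with coefficients in $G$, we have $w(\theta(p_1),\dots,\theta(p_k))\neq1$ if and only if there are $V\in\tau$ and boxes $O_i\ni p_i$ such that $w(\bar g)\notin V$ for almost all $\bar g\in\prod F^{-1}(O_i)$. So the solutions of $w=1$ form a closed $\R$-definable set.

In particular, the map $\kappa$ which sends $p$ to the lexicographically least point of its $\theta$-fibre is $\R$-definable. Since $\theta\kappa F=\iota$, the map $\kappa F$ also determines $\tau$. By minimality of $n$ its generic values are free, so the image of $\kappa$ has interior. By o-minimality $\kappa$ is injective on some sub-box. Thus we may assume that $\theta$ is injective.

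Choose again a generic $x\in Z$ with $p_0=F(x)$ free in $L$, and put $\chi(p)=\iota(x)^{-1}\theta(p)$.

\claim{2}{For each closed box $O$ around $p_0$ and $g\in\iota(G)$, there is a box $O'\ni p_0$ with $\chi(O')\chi(O')^{-1}\subseteq\chi(O)$ and $\chi(O')^g\subseteq\chi(O)$.}
There is a neighbourhood $U$ with $xUU^{-1}\asub F^{-1}(O)$. By Corollary \ref{free}(3), $F(xU\cap Z)$ is essentially dense in a box $O'\ni p_0$. The set of $(p,p')$ with $\chi(p)\chi(p')^{-1}\in\chi(O)$ is a projection of a closed $\R$-definable set, so it is closed. It contains $(F(xu),F(xu'))$ for all generic $(u,u')\in U^2$, and hence it contains $O'\times O'$. Conjugation is treated in the same way. \cqed

So $\chi$ pulls the group law back to an $\R$-definable local group on a box $O_0\ni p_0$. Its operations are continuous, since they have closed graphs and take values in a closed box. Let $E\leq\hat G$ be generated by $\iota(G)$ and $\chi(O_0)$, for $O_0$ small. By Claim 2, the sets $\chi(O)$ with $O\ni p_0$ form a basis at $1$ for a group topology on $E$, finer than that of $\hat G$. Their preimages in $G$ are heavy, so $\iota$ is continuous. The image $\iota(G)$ is dense because $F(Z)$ is dense in $L$. Finally, the condition $\theta(p)=\iota(xg)$ is definable in $g$ and $p$ when $p$ ranges over a definable set. By the proof of Theorem \ref{omin}, it is definable whether the corresponding closed set is non-empty, and its unique point is a definable function of $g$.
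\end{proof}

\section{Linear groups}

We need two facts about o-minimal structures. A point is \emph{non-trivial} if, over some parameters, it belongs to a triple which is dependent but pairwise independent.

\begin{fact}[\cite{PS}]\label{tri}
A non-trivial point of a saturated o-minimal structure has an interval around it which either carries a definable real closed field, or is an interval of an ordered vector space on which all definable maps are piecewise affine.
\end{fact}

\begin{fact}[\cite{PPS1,PPS2}]\label{lie}
Let $R$ be a real closed field in an o-minimal structure. Definable local groups over $R$, and their definable local homomorphisms, are $C^1$ in suitable charts. A definable local automorphism with identity differential is the identity near $1$. A definable subgroup of $\GL_N(R)$ has a Lie algebra of the same dimension, and inclusion of definably connected subgroups is equivalent to inclusion of their Lie algebras.
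\end{fact}

\begin{lemma}\label{split}
Near $1$, a Lie envelope $E$ is a direct product of $\R$-definable local groups $E_0\times E_1\times\dots\times E_r$, whose germs are normalized by $E$. Here $E_0$ is abelian with open power maps, and for $j>0$, $E_j$ is a $C^1$ local group over a real closed field $R_j$. There are no definable bijections between intervals belonging to different factors.
\end{lemma}
\begin{proof}
Translate the chart so that it is centred at a free point $a$. Writing $a$ as a product of two elements, each independent from $a$, we see that every coordinate of $a$ is non-trivial. Choose intervals around these coordinates as in Fact \ref{tri}. Put two coordinates in the same class when there is a definable bijection between subintervals. By translation, such a bijection then exists between neighbourhoods of the coordinates themselves.

By the monotonicity theorem, a continuous definable map from a box in some of the classes to an interval of another class is constant. So the points whose coordinates outside a given class are those of the identity form a local subgroup, whose germ is invariant under every definable local automorphism. Since $E=\iota(G)\chi(O_0)$, this includes all conjugations. These subgroups commute. Their product is direct, and it is open by dimension.

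In a vector space class, multiplication is affine near a generic pair, so the local group is additive. Let $E_0$ be the product of these factors. For the others use Fact \ref{lie}.
\end{proof}

Let $\Ad_j$ be the action of $E$ on the tangent space of $E_j$. It is continuous, and it is $\R$-definable on the chart. It is also definable on $G$. Indeed, for $M$ in a definable set of matrices, ``$\Ad_j(g)=M$'' is an $\varepsilon$--$\delta$ condition which can be tested on dense definable sets, and compactness applies.

From now on $R$ denotes a real closed field on an interval of $\R$, and $\Omega=R(i)$. These fields need not be definable, but they are small unions of definable sets, on which the field operations are definable.

\begin{proposition}\label{linear}
Suppose that $G$ is non-abelian and definably simple, and has a heavy subset with heavy complement. Then for some $R$, $G$ embeds definably as a Zariski dense subgroup of $H(\Omega)$, where $H$ is a simple algebraic group of adjoint type.
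\end{proposition}
\begin{proof}
Choose $\tau$ such that the given subset does not cut some $\tau$-neighbourhood of a generic point. The intersection of all $V\in\tau$ is a proper definable normal subgroup, so it is trivial. Hence $G$ embeds in a Lie envelope.

An element $g\neq1$ of $G$ close to $1$ centralizes the germ of $E_0$. If all $\Ad_j(g)$ were trivial, then $C_G(g)$ would be heavy, so of finite index, and $g$ would be central. So some $\Ad_j$ is non-trivial on $G$, and hence faithful. By definable simplicity the Zariski closure of the image is connected and perfect. Project it onto a simple adjoint quotient.
\end{proof}

A dense subgroup of a Lie group can be torsion-free. The next result says that this does not happen here, once the closure contains a compact semisimple group.

\begin{proposition}\label{torsion}
Let $G\leq\GL_N(R)$ be definable, and suppose that $a^8$ is generic in $G$ whenever $a$ is. Let $\varphi$ be an algebraic homomorphism from $\SU_2(R)$ into the closure $\bar G$ of $G$, and put $j=\varphi(\operatorname{diag}(i,-i))$. Then for every box $O$ around $1$ there are generic elements $a\in O$ and $a'\in Oj$ of $G$ with $a^8=a'^8$.
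\end{proposition}
\begin{proof}
Let $X$ and $X'$ be the sets of eighth powers of elements of $G\cap O$ and of $G\cap Oj$. We must show that $X\cap X'$ is heavy.

A generic box around a generic point of $G$ meets $G$ in a heavy set, so the linear topology is coarser than the canonical one. Choose a definable topology $\tau$ refining it, such that every generic point of $X$ or $X'$ has a $\tau$-neighbourhood almost contained in that set. Let $E\supseteq G$ be a Lie envelope for $\tau$. Definable Cauchy filters converge in $\GL_N(R)$, so the inclusion extends to a continuous homomorphism $\rho:E\to\bar G$, which is $\R$-definable on the chart.

The elements of $E$ centralizing the germ of $E_0$ form an open subgroup, which meets $G$ in a definable subgroup of finite index. The closure of the latter still contains the image of $\varphi$, so we pass to these subgroups. Let $\sigma=(\rho,\Ad_1,\dots,\Ad_r)$, and let $\Gamma$ be the closure of $\sigma(G)$ in the product of the corresponding general linear groups. It is $\R$-definable.

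\claim{1}{$\sigma:E\to\Gamma$ is open.}
Choose $x\in G$ such that $\sigma(G)$ is a locus of $\sigma(x)$, by Corollary \ref{free}(1) and compactness. For a closed box $Q$ around the centre of the chart, $x\chi(Q)$ contains an open subset of $G$ around $x$ with independent parameters. So the closed set $\sigma(x\chi(Q))$ contains a neighbourhood of $\sigma(x)$ in $\Gamma$. \cqed

\claim{2}{The image under $\sigma$ of $E'=C_E(\ker\sigma)$ contains the definably connected component $\Gamma^0$.}
Each $\nu\in\ker\sigma$ centralizes a neighbourhood of $1$. So its centralizer meets the chart in an open and closed $\R$-definable set, and it contains $\chi(O_0)$. Also $C_G(\nu)$ is definable, since $\nu$ is the limit of a definable filter, and it has finite index. There are boundedly many such subgroups, and the image of any finite intersection of them has closure containing $\Gamma^0$. Given $\gamma\in\Gamma^0$, Claim 1 and saturation provide $g$ in all these subgroups with $\gamma\in\sigma(g\chi(O_0))$. \cqed

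We may assume $\varphi$ is non-trivial. By Lemma \ref{split}, $\rho$ is trivial on all local factors but one, say $E_1$, and we may take $R_1=R$. Let $\Gamma_1$ be the subgroup of $\Gamma$ on which $\Ad_2,\dots,\Ad_r$ are trivial. It is a linear group over $R$ containing $\sigma(E_1)$. By the argument of Claim 1, $\rho(E_1)$ is open in $\bar G$, so the Lie algebra of $\Gamma_1$ maps onto that of $\bar G$. By Levi's theorem $d\varphi$ lifts. Every representation of $\mathfrak{su}_2$ integrates to an algebraic representation of $\SU_2$. So by Fact \ref{lie}, $\varphi$ lifts to an algebraic homomorphism $\varphi':\SU_2(R)\to\Gamma_1^0$.

Let $C$ be the image under $\varphi'$ of the diagonal circle. Its preimage $\tilde C$ in $E'$ is a central extension of $C$. Commutators define a bimultiplicative map on $C\times C$. Since $C$ is divisible, lifts of torsion elements are central in $\tilde C$. Let $t\in\tilde C$ lift $\varphi'(\operatorname{diag}(\zeta,\zeta^{-1}))$, where $\zeta^{-2}=i$. Let $w\in E'$ lift the image of an element inverting the circle. Put $z=t^{-1}t^w$. Then $\rho(z)=j$, and since $t^8$ is central in $E'$,
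\[ z^8=t^{-8}(t^8)^w=1. \]

Let $y\in\tilde C$ lift $\varphi'(\operatorname{diag}(\lambda,\lambda^{-1}))$, where $\lambda$ is close to $1$ and not a root of unity, and put $y'=yz$. Then $\rho(y)\in O$, $\rho(y')\in Oj$ and $y^8=y'^8$.

The eighth power map of $E$ is open at $y$ and at $y'$. Indeed, $u\mapsto y^{-8}(yu)^8$ respects the local factors. On $E_0$ it is the eighth power, and on $E_l$ its differential is $\sum_{k=0}^7\Ad_l(y)^{-k}$. The eigenvalues of $\Ad_l(y)$ are powers of $\lambda$, so none is a non-trivial root of unity, and this differential is invertible. For $y'$ replace $\lambda$ by $\lambda i$.

So some open $N\ni y^8$ consists of eighth powers from $\rho^{-1}(O)$, and also of eighth powers from $\rho^{-1}(Oj)$. The generic elements of $G$ are dense in $E$. Hence the generic points of $X$ are dense in $N$, and so are those of $X'$. By the choice of $\tau$, some non-empty open subset of $G\cap N$ is almost contained in $X$, and a smaller one is almost contained in $X'$ as well.
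\end{proof}

\begin{corollary}\label{field}
If $\Omega$ has a definable subfield, then $R$ has a definable real closed subfield $K$, which is contained in every definable subfield of $\Omega$.
\end{corollary}
\begin{proof}
Let $K$ be the intersection of a definable subfield with $R$. Its closure is an infinite $\R$-definable additive group, so $K$ is dense in $R$. Suppose that $K(i)$ has a proper finite extension $K'$. Two different $K(i)$-embeddings of $K'$ into $\Omega$ map it densely into $\Omega^2$. So $\SL_2(K')$ is dense in $\SL_2(\Omega)^2$.

For generic $a\in\SL_2(K')$, the element $a^8$ is regular semisimple, and $a$ is algebraic over it. Apply Proposition \ref{torsion}, with $\varphi$ the inclusion into the first factor. The resulting $a$ and $a'$ lie in the torus centralizing $a^8$, so $u=a^{-1}a'$ satisfies $u^8=1$. Its second component is close to $1$, so it equals $1$, and then $u=1$. But its first component is close to $j\neq1$, a contradiction.

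So $K(i)$ is algebraically closed and $K$ is real closed. The intersection of $K$ with another definable subfield is real closed for the same reason. By dimension $K$ is finite over it, so the two are equal.
\end{proof}

\section{Definably simple groups}\label{simple}

We write $\zd$ for the dimension of the Zariski closure over $\Omega$.

\begin{lemma}\label{LP}
Let $G$ be a definable Zariski dense subgroup of a simple adjoint group $H(\Omega)$, and put $c=\dim G/\zd H$. Then $\dim S\leq c\zd S$ for all definable $S\subseteq G$. For $z\in G$ we have $\dim z^G=c\zd z^H$, and the Zariski closure of $C_G(z)$ has finite index in $C_H(z)$.
\end{lemma}
\begin{proof}
Call $S$ irreducible if all its heavy subsets have the same irreducible Zariski closure as $S$. By Noetherianity, a counterexample contains an irreducible one. Let $S,S'$ be irreducible counterexamples whose closures $V,V'$ have respectively least and greatest dimension. Then $V$ is infinite and $V'\neq H$.

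For some $g\in G$, the closure $V''$ of $VgV'$ has larger dimension than $V'$. Otherwise all conjugates of $V^{-1}V$ would stabilize $V'$, contradicting simplicity. The set $S\times S'$ is irreducible in $V\times V'$. So off a light subset, the fibres of $(s,s')\mapsto sgs'$ have Zariski dimension at most
\[ e=\zd V+\zd V'-\zd V''<\zd V. \]
They embed in $S$, so by minimality they have dimension at most $ce$. Restrict to a heavy subset on which the fibres have constant dimension. Its image is irreducible with closure $V''$, and it has dimension at least $\dim S+\dim S'-ce>c\zd V''$. This contradicts maximality.

The last assertions follow from $\dim G=\dim z^G+\dim C_G(z)$.
\end{proof}

\begin{corollary}\label{involution}
If moreover $H$ has rank at least 2, then $G$ contains an involution.
\end{corollary}
\begin{proof}
The Lie algebra $\mathfrak l$ of the closure $\bar G$ is a non-zero $G$-invariant $R$-subspace of $\h=\operatorname{Lie}H$. Both $\mathfrak l+i\mathfrak l$ and $\mathfrak l\cap i\mathfrak l$ are ideals, so $\mathfrak l$ is $\h$ or a real form of $\h$. Over the reals every simple Lie algebra other than $\mathfrak{sl}_2(\mathbb R)$ contains $\mathfrak{su}_2$, and this transfers to $R$. So there is a non-trivial $\varphi:\SU_2(R)\to\bar G$, and then $j\neq1$.

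By Lemma \ref{LP}, $a^8$ is regular semisimple for generic $a\in G$, so $a$ is algebraic over $a^8$. Proposition \ref{torsion} gives distinct $a,a'$ in the torus $C_H(a^8)$ with $(a^{-1}a')^8=1$.
\end{proof}

Suppose that the field $K$ of Corollary \ref{field} exists. A \emph{$K$-set} is a semialgebraic subset of a finite-dimensional $K$-subspace of some $\Omega^l$. Its dimension is $\dim K$ times its semialgebraic dimension. Call $y$ \emph{$K$-generic} over $A$ if it is a generic point of an $A$-definable $K$-set. This property is preserved under adding independent parameters and under forming independent pairs. It is also preserved by polynomial maps over $\Omega$ with coefficients in $A$: the image of a $K$-set is a $K$-set, and we may assume that the fibres have constant dimension.

\begin{lemma}\label{A1}
Let $G$ be a definable Zariski dense subgroup of $\mathrm{PGL}_2(\Omega)^m$ which projects injectively to each factor. Then $K$ exists, and over some parameters $G$ has a non-algebraic $K$-generic element.
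\end{lemma}
\begin{proof}
Let $\tilde G$ be the preimage of $G$ in $\SL_2(\Omega)^m$. Let $\tr:\tilde G\to\Omega^m$ be the tuple of traces, and $\mathcal T$ its image. Write $\dim G=3c$. By Lemma \ref{LP}, non-central conjugacy classes have dimension $2c$, so $\dim\mathcal T\leq c$.

For a generic pair $(a,b)$ from $\tilde G$, put $x=\tr a$, $y=\tr b$ and $z=\tr ab$. Applying Lemma \ref{LP} in the first factor, we get $\dim(a/x)\leq2c$ and $\dim(b/ayz)\leq c$. So $\dim(xyz)\geq3c$. Thus $\dim\mathcal T=c$, and $x,y,z$ are independent generics of $\mathcal T$. Moreover
\[ xy-z=\tr(ab^{-1})\in\mathcal T. \]
By Lemma \ref{rect} there are heavy $Y,Z\subseteq\mathcal T$, with $z\in Z$ and parameters independent from $z$, such that for each $z'\in Z$ we have $xy'-z'\in\mathcal T$ for almost all $y'\in Y$. As $x$ is invertible, subtraction on $\mathcal T\times\mathcal T$ has fibres of dimension at least $c$ over $D=Z-Z$. Hence $\dim D=c$.

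\claim{}{$K$ exists, and $z$ lies in a coset of a $K$-subspace of $\Omega^m$ of dimension $c$ (as a definable set), defined over independent parameters.}
Write $P\approx Q$ if $P$, $Q$ and $P-Q$ all have dimension $c$. The identity $p-p'=(p-q)+(q-p')$ shows, on counting dimensions of fibres, that $\approx$ is transitive. The set $S=\{s:\dim(Z\cap(Z+s))=c\}$ has dimension $c$, since it contains the differences of generic pairs from $Z$. If $P\approx Z\approx Q$, the identity
\[ p-q-s=(p-u)-(q-(u-s)),\qquad u\in Z\cap(Z+s), \]
shows in the same way that $P-Q\approx S$. Taking $P=Q=Z$, we deduce $Z\approx S$. So $P-Q\approx Z$.

It follows that $\{0\}\cup\{\lambda\in\Omega:\lambda Z\approx Z\}$ is a field. Its elements are quotients of coordinates of elements of $D$, because $(z_1,z_2)\mapsto\lambda z_1-z_2$ is not injective on $Z^2$. So this field is definable. Hence $K$ exists and is contained in it.

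For each $\lambda\in K^*$, a fibre of that map gives a set of dimension $c$ of elements $v\in D$ with $\lambda v\in D$. So the set $D_1$ of $v\in D$ such that $\lambda v\in D$ for a heavy set of $\lambda\in K$ has dimension $c$. If $D_1$ contains $l$ vectors linearly independent over $K$, then the sum of $l$ copies of $D$ has dimension at least $l\dim K$. But this sum has dimension $c$. So the $K$-span $V$ of $D_1$ is definable of dimension $c$. Since $\dim(Z+D_1)=c$, the set $Z$ meets only finitely many cosets of $V$. \cqed

By Zariski density, choose $a_1,\dots,a_4\in\tilde G$ which form a basis of the matrix algebra in each factor, and such that $h\mapsto(\tr ha_1,\tr ha_2,\tr ha_3)$ has finite fibres on $\SL_2(\Omega)^m$. Let $g\in\tilde G$ be generic over them. Each $ga_l$ is the product of a generic pair. So $\tr ga_l$ lies in a coset $V_l$ as in the Claim, and we may take all the parameters independent from $g$. The set
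\[ \{h\in\SL_2(\Omega)^m:\tr ha_l\in V_l\text{ for }l\leq4\} \]
is a $K$-set of dimension at most $3c$ which contains $g$. Thus $g$ is $K$-generic, and so is its image under the adjoint representation.
\end{proof}

\begin{proposition}\label{descent}
Let $G\leq\GL_N(\Omega)$ be definable, and suppose that the identity component $H$ of its Zariski closure is reductive and non-abelian. Then $K$ exists, and over some parameters $G$ has a non-algebraic $K$-generic element.
\end{proposition}
\begin{proof}
We use induction on $\zd H$, and we may assume $G\leq H$.

It suffices to treat the image of $G$ in the adjoint group. Indeed, for $g\in G$ the commutator $y\mapsto[y,g]$ is a polynomial map from that image into $G$. By Zariski density, finitely many such maps are jointly injective. So one of them sends a given non-algebraic $K$-generic element to another.

Thus let $H=\prod H_l$, with $H_l$ simple and adjoint. If some projection has a non-trivial kernel on $G$, the closure of this kernel is a proper non-trivial subproduct, and induction applies. So assume that all projections are injective. If all $H_l$ have rank 1, use Lemma \ref{A1}.

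Otherwise, say $H_1$ has rank at least 2. By Corollary \ref{involution}, $G$ contains an involution $z$. The centralizer of $z$ in each $H_l$ is a proper subgroup with reductive identity component. In $H_1$ this component is non-abelian, because one of three roots $\alpha,\beta,\alpha+\beta$ takes the value $1$ at $z$. By Lemma \ref{LP}, the identity component of the closure of $C_G(z)$ projects onto each of these components. So it is reductive and non-abelian, and induction applies to $C_G(z)$.
\end{proof}

\setcounter{proven}{0}
\begin{proven}
Let $G$ be an infinite non-abelian definably simple group of finite $\uth$-rank, definable in a rosy theory with NIP. Then either $G$ has finite Morley rank, or $G$ is definably isomorphic to $\Aut(\g)^0$, for a finite-dimensional simple Lie algebra $\g$ over a definable real closed field.
\end{proven}
\begin{proof}
Suppose that $G$ does not have finite Morley rank. By Section \ref{rank} and Proposition \ref{linear}, we may regard $G$ as a definable Zariski dense subgroup of a simple adjoint group $H(\Omega)\leq\SL(\h)$. By Proposition \ref{descent}, $K$ exists and $G$ has non-algebraic $K$-generic elements. Choose one, $y$, of the greatest possible dimension $e\dim K$, over any parameter set.

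The point $y$ is generic in a $K$-set $\hat Y\subseteq H(\Omega)$, so $\hat Y$ is smooth there. Then $\g_y=y^{-1}T_y\hat Y$ is an $e$-dimensional $K$-subspace of $\h$. Given $g\in G$, let $y_1,y_2$ be conjugates of $y$, with $y_1,y_2,g$ independent. The element $y_1gy_2^{-1}\in G$ is $K$-generic over $g$. By maximality, the map $(u,v)\mapsto ugv^{-1}$ on $\hat Y^2$ has rank at most $e$ at the generic point $(y_1,y_2)$. Up to translation, the image of its differential is $\g_{y_1}+\Ad(g)\g_{y_2}$. Therefore
\[ \g_{y_1}=\Ad(g)\g_{y_2}. \]
Taking $g=1$, we see that $\g_{y'}$ equals $\g:=\g_y$ for every conjugate $y'$ independent from $y$. Taking $g$ arbitrary, and $y_1,y_2$ independent from $y$ and $g$, we see that $\g$ is $G$-invariant. As $\g\neq0$, it spans $\h$ over $\Omega$.

Let $G^+\geq G$ be the stabilizer of $\g$ in $H(\Omega)$. Restriction to $\g$ identifies it with an algebraic subgroup of $\GL_K(\g)$. Its Lie algebra $\g^+$ is a $K$-subalgebra of $\h$ normalizing $\g$. The $K$-set $\hat Y\cap G^+$ contains a conjugate $y'$ independent from $y$, hence a neighbourhood of $y'$ in $\hat Y$. So $\g\subseteq\g^+$, and $\g$ is an ideal of $\g^+$.

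The radical of $\g^+$ spans a solvable ideal of $\h$, so $\g^+$ is semisimple. The ideal complementary to $\g$ centralizes $\h$, so it is zero. Thus $\g^+=\g$ is semisimple, and $G\leq\Aut(\g)$, with
\[ \dim\Aut(\g)=e\dim K\leq\dim G. \]
Hence $G$ has finite index in $\Aut(\g)$, and by definable simplicity $G\leq\Aut(\g)^0$.

By the Cartan decomposition and transfer from the reals, every element of $\Aut(\g)^0$ is a product of two $n$th powers, for each $n$. So this group has no proper subgroup of finite index, and $G=\Aut(\g)^0$. Since $G$ is definably simple, $\g$ is simple.
\end{proof}

A simple Lie algebra over a real closed field is defined over the real algebraic numbers \cite{PPS2}. This gives the elementary equivalence with a real Lie group stated in the introduction.

\begin{proven}
If moreover $G$ has fsg or is definably amenable, then either $G$ has finite Morley rank, or it is a definably compact simple Lie group over a definable real closed field.
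\end{proven}
\begin{proof}
Under NIP, fsg implies definable amenability \cite{HPP}. An invariant measure on $G=\Aut(\g)^0$ restricts to one on its semialgebraic subsets. A definably amenable, definably simple semialgebraic group is definably compact \cite{CP}.
\end{proof}

\begin{proven}
If $G$ is as in Theorem \ref{T1} and $\uth(G)\leq3$, then $G$ is isomorphic to $\mathrm{PSL}_2(K)$ with $K$ algebraically closed or real closed, or to $\mathrm{SO}_3(K)$ with $K$ real closed.
\end{proven}
\begin{proof}
In the case of Proposition \ref{stable}, $G$ is a simple group of Morley rank at most 3. By Cherlin \cite{Ch} and Fr\'econ \cite{Fr}, it is $\mathrm{PSL}_2$ of an algebraically closed field. In the other case $\dim_K\g\leq3$, so $\g$ is $\mathfrak{sl}_2(K)$ or $\mathfrak{so}_3(K)$.
\end{proof}

Finiteness of the rank was used throughout, beginning with Proposition \ref{defdim}. We expect the dichotomy to hold without it.

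\begin{conjecture}
An infinite non-abelian definably simple superrosy group with NIP is either superstable or a simple Lie group over a definable real closed field.
\end{conjecture}

\end{document}
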